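\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CFL}{\mathcal{CFL}}
\newcommand{\HFLh}{\widehat{\mathrm{HFL}}}
\newcommand{\HFKh}{\widehat{\mathrm{HFK}}}
\newcommand{\Kht}{\widetilde{\mathrm{Kh}}}
\newcommand{\alphas}{\boldsymbol\alpha}
\newcommand{\betas}{\boldsymbol\beta}
\newcommand{\gammas}{\boldsymbol\gamma}
\newcommand{\pts}{\mathbf p}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\CKh}{CKh}
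\DeclareMathOperator{\SFH}{SFH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[An integral skein relation for the full link Floer complex]{An unoriented skein relation for the full link Floer complex over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the full link Floer complex, with integer coefficients, satisfies an unoriented skein exact triangle in every closed $3$-manifold, once the sums $U_j+V_j$ belonging to the different components are identified. For knots no variables are identified. We also lift to the integers the triangle of Vela-Vick and Wong for sutured tangle complements. By iterating the triangle, we show that the full knot Floer complex is a deformation of the $U(2)$-equivariant Khovanov complex of the mirror. This gives spectral sequences over $\Z$ from reduced Khovanov homology to $\HFKh$ and from reduced Bar-Natan homology to $\mathrm{HFK}^-$, and proves Rasmussen's rank inequality over every field.
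\end{abstract}

\maketitle

\section{Introduction}

Knot Floer homology \cite{OS04,Ras03} and its extension to links \cite{OS08} come in several versions. The strongest is the full complex $\CFL(Y,L)$ of an oriented link $L$ in a closed, connected, oriented $3$-manifold $Y$. It has two variables $U_j,V_j$ for each component of $L$. Setting all of them to zero and taking homology gives $\HFLh(Y,L)$. Abouzaid and Manolescu \cite{AM} have fixed canonical signs for the theory, and we use their signs throughout.

Manolescu \cite{Man07} found an exact triangle relating the hat versions, over $\F_2$, of a link in $S^3$ and its two resolutions at a crossing. Two of the three groups in it are doubled. Wong \cite{Won17} lifted this triangle to $\Z$ using grid diagrams. Vela-Vick and Wong \cite{VW} extended it, over $\F_2$, to tangles in arbitrary $3$-manifolds; see also \cite{PW,Zib20}, and see \cite{Eft} for triangles of oriented rational tangles. The strongest result for links so far is due to Nahm \cite{Nah1}. His triangle has no doubled terms, and holds over $\F_2$ for the specialization $U_j=V_j$ of the full complex.

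Much of the interest in these triangles comes from Rasmussen's conjecture \cite{Ras05} that reduced Khovanov homology has at least the rank of $\HFKh$. Baldwin and Levine \cite{BL} iterated Manolescu's triangle, and Baldwin, Levine, and Sarkar \cite{BLS} studied the conjecture for links, stated over an arbitrary field. A spectral sequence proving it was constructed over $\mathbb Q$ by Dowlin \cite{Dow} and over $\F_2$ by Nahm \cite{Nah2}. Nahm asks whether his triangle and spectral sequence exist over $\Z$.

The goal of this paper is to prove both over $\Z$, while keeping the two variables distinct. Define
\[
 \C(Y,L)=\CFL(Y,L)\big/\bigl(U_i+V_i-U_j-V_j\bigr)_{i,j}.
\]
For a knot this is the full knot Floer complex. If $L$ has a marked point, we write $U,V$ for the variables of the marked component. We compute $\CFL$ from a multi-pointed diagram, as recalled in Section~\ref{ssec:link}, and use power series coefficients unless stated otherwise.

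A \emph{skein triple} consists of three links, or tangles, that agree outside a ball and are a crossing and its two resolutions inside it. We index them by $k\in\Z/3$, in the cyclic order used in \cite{VW}.

\begin{maintheorem}\label{thm:main}
Let $L_0,L_1,L_2$ be a skein triple of links in $Y$, with a marked point outside the ball and with common basepoints as in Section~\ref{ssec:mainproof}. Orient the three links in any way that agrees at the marked point. There are $\Z[[U,V]]$-linear chain maps $F_k\colon\C(Y,L_k)\to\C(Y,L_{k+1})$ such that
\[
 \C(Y,L_k)\simeq\Cone\bigl(F_{k+1}\colon\C(Y,L_{k+1})\to\C(Y,L_{k+2})\bigr)
\]
over $\Z[[U,V]]$. In particular, the groups $H_*(\C(Y,L_k)\otimes S)$ form an exact triangle for every $\Z[[U,V]]$-module $S$.
\end{maintheorem}

Modulo $2$, setting $U=V$ forces $U_j=V_j$ for all $j$, and we get a triangle between the groups of \cite{Nah1}. The relations defining $\C$ cannot simply be dropped. Two unknots and a two-component unlink form a skein triple, but the homology of $\CFL$ has rank one over $\Z[[U,V]]$ for the unknot and infinite rank for the unlink.

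The same local computation lifts to $\Z$ the main theorem of \cite{VW} in the case of empty bordered boundary. Here $\SFH$ is sutured Floer homology \cite{Juh}.

\begin{maintheorem}\label{thm:sutured}
Let $M_0,M_1,M_2$ be the complements of a skein triple of tangles in a compact oriented $3$-manifold, with balanced sutured structures that agree outside the ball. Suppose that the part of $\partial M_k$ in the ball lies in $R_+$, and that each of its four boundary circles can be joined to a suture by a path in $R_+$ outside the ball. Then there is an exact triangle
\[
 \dotsb\to\SFH(M_0;\Z)\to\SFH(M_1;\Z)\to\SFH(M_2;\Z)\to\SFH(M_0;\Z)\to\dotsb.
\]
\end{maintheorem}

Next, let $\CKh(D)$ be the Khovanov complex of a marked diagram $D$ for the Frobenius algebra
\begin{equation}\label{eq:frob}
 A=\Z[h,t][X]/(X^2-hX+t),\qquad \Delta(1)=X\otimes1+1\otimes X-h,
\end{equation}
over $\Z[h,t]$; see \cite{Kho06}. We identify $A$ with $\Z[U,V]$ by $X=U$, $h=U+V$, and $t=UV$. The marked point makes $\CKh(D)$ a complex of free $A$-modules. Setting $V=0$ gives the reduced Bar-Natan complex, and setting $U=V=0$ gives the reduced Khovanov complex. A bar denotes the mirror.

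\begin{maintheorem}\label{thm:kh}
Let $D$ be a connected diagram, with at least one crossing, of a marked link $L\subset S^3$. Give $L$ four basepoints at each crossing, and use polynomial coefficients. Then
\[
 \C(S^3,L)\simeq\bigl(\CKh(\overline D),\ d_1+d_3+d_5+\dotsb\bigr)
\]
over $\Z[U,V]$. Here $d_1$ is the Khovanov differential, and $d_k$ raises the homological grading by $k$ and the quantum grading by $2k-2$.
\end{maintheorem}

\begin{maincorollary}\label{cor:ss}
Let $K\subset S^3$ be a knot. With coefficients in $\Z$, or in any commutative ring, there are spectral sequences
\[
 \Kht(\overline K)\Longrightarrow\HFKh(K),\qquad
 \widetilde{\mathrm{BN}}(\overline K)\Longrightarrow\mathrm{HFK}^-(K).
\]
For every link $L\subset S^3$ with $\ell$ components and every field $\F$,
\[
 \dim\HFLh(L;\F)\le 2^{\ell-1}\dim\Kht(L;\F).
\]
\end{maincorollary}

The obstacle to keeping both variables is curvature. The three elementary tangles correspond to three circles on a sphere with four basepoints $p_1,\dots,p_4$. These circles have different curvatures, namely $p_1p_2+p_3p_4$, $p_1p_4+p_2p_3$, and $p_1p_3+p_2p_4$. Our strategy is to tensor each circle with a matrix factorization of rank two, involving one new variable, so that the curvatures become equal. The skein maps, including their signs, are then forced by the uniqueness of a Clifford module. Exactness can be tested with all variables set to zero, where it comes from a single quadrilateral.

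Several ingredients are borrowed. The three circles and the quadrilateral are those of \cite{Man07,VW}. Dowlin \cite{Dow} used matrix factorizations to cancel curvature in an oriented cube of resolutions, and the calculus of Koszul factorizations comes from \cite{KR}. Higher compositions vanish for degree reasons, as in \cite{BL,Nah2}. Nahm \cite{Nah1} had the idea of reading off the planar band maps from exactness.

We do not treat a nonempty bordered boundary, for which the result of \cite{VW} over $\F_2$ is not superseded. We also do not claim that the later pages of the spectral sequences are link invariants.

\subsection*{Organization}
Section~\ref{sec:alg} collects the algebra. In Section~\ref{sec:setup} we define the objects attached to the elementary tangles, state the key proposition, and deduce Theorem~\ref{thm:main}. Section~\ref{sec:poly} proves that proposition and Theorem~\ref{thm:sutured}. Section~\ref{sec:kh} proves Theorem~\ref{thm:kh} and Corollary~\ref{cor:ss}.

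\section{Algebraic preliminaries}\label{sec:alg}

Modules are $\Z/2$-graded by \emph{parity}, ring variables are even, and tensor products carry Koszul signs. The symbol $\simeq$ means homotopy equivalence up to a shift of parity. In this section, $R$ is a power series ring over $\Z$ in finitely many variables. The statements also hold for polynomial rings, provided the modules have a further $\Z$-grading in which the variables and the differentials have degree $-1$.

A \emph{factorization} with \emph{potential} $W\in R$ is a free module of finite rank with an odd endomorphism $D$ such that $D^2=W$. Potentials add under tensor product. The module $\Hom(K,K')$, with $d\phi=D'\phi-(-1)^{|\phi|}\phi D$, has potential $W'-W$. Let $K(x;y)$ be $R\epsilon_0\oplus R\epsilon_1$ with $D\epsilon_0=x\epsilon_1$ and $D\epsilon_1=y\epsilon_0$. For lists $x$ and $y$, put $K(x;y)=\bigotimes_iK(x_i;y_i)$. Its dual is $K(-x;y)$, up to parity. A list of linear forms is \emph{primitive} if it extends to a $\Z$-basis of the linear forms.

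\begin{lemma}\label{lem:rigid}
Let $x_1,\dots,x_r,y_1,\dots,y_r$ be primitive. A factorization of rank $2^r$, with potential $\sum x_iy_i$ and with linear matrix entries, is isomorphic by a constant matrix to $K(x;y)$ or to its parity shift.
\end{lemma}

\begin{proof}
Extend the list to a basis by forms $t_j$, and write $D=\sum x_iP_i+\sum y_iQ_i+\sum t_jS_j$. The integer matrices $P_i,Q_i$ satisfy the relations of the split Clifford algebra, which is $\End(\Lambda^*\Z^r)$. The lattice on which they act is therefore $\Lambda^*\Z^r\otimes E$, with $E$ of rank one. Each $S_j$ supercommutes with this algebra, so it comes from an odd endomorphism of $E$. Hence $S_j=0$.
\end{proof}

The next lemma is the exclusion of variables of \cite{KR}.

\begin{lemma}\label{lem:exclude}
Let $y,t$ be lists that together are primitive, and let $M$ have potential $-\sum x_iy_i$. There is an $R$-linear chain map $M\otimes K(x;y)\to M/(y)M$ that is a homotopy equivalence over $\Z[[t]]$.
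\end{lemma}

\begin{proof}
By induction we may assume that $y$ is a single form. Send $M\epsilon_1$ to zero and reduce $M\epsilon_0$ modulo $y$. This surjection splits as a map of $\Z[[t]]$-modules. Its kernel $M\epsilon_1\oplus yM\epsilon_0$ is contracted by $ym\epsilon_0\mapsto(-1)^{|m|}m\epsilon_1$.
\end{proof}

Write $\sigma_2(a)=\sum_{i<j}a_ia_j$. Given two lists $a,b$ of $m$ linear forms with the same sum, define
\begin{equation}\label{eq:Kab}
 K[a,b]=K(x;y),\qquad x_i=\sum_{j\le i}(a_j-b_j),\quad y_i=a_{i+1}-b_i\quad(1\le i<m).
\end{equation}

\begin{lemma}\label{lem:sym}
The potential of $K[a,b]$ is $\sigma_2(a)-\sigma_2(b)$. Up to isomorphism and parity shift, $K[a,b]$ does not depend on the orders of $a$ and $b$.
\end{lemma}

\begin{proof}
Put $x_m=0$. The list $(b_1,\dots,b_{i-1},b_i+x_i,a_{i+1},\dots,a_m)$ is $a$ for $i=1$ and $b$ for $i=m$. Passing from $i$ to $i+1$ replaces the pair $(b_i+x_i,a_{i+1})$ by $(b_i,a_{i+1}+x_i)$, which lowers $\sigma_2$ by $x_iy_i$. This proves the first claim.

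For the second, it suffices to treat the universal case $R=\Z[[a,b]]/(\sum a_i-\sum b_i)$. There the linear forms have rank $2m-1$. The $2m-2$ forms $x_i,y_i$ span all differences of entries of $a$ and $b$, so the quotient by their span is $\Z$. They are thus primitive, and Lemma~\ref{lem:rigid} applies.
\end{proof}

\begin{lemma}\label{lem:nak}
A finite free complex over $R$ is contractible if it is acyclic modulo the variables.
\end{lemma}

\begin{proof}
The reduction is an acyclic complex of free abelian groups, so it has a contraction. Lift this to a map $H$. Then $dH+Hd$ is a null-homotopic chain map that is congruent to the identity, and so is invertible.
\end{proof}

Finally we recall the triangle detection lemma of \cite{OS05}, in the signed form of \cite[Lemma~7.1]{KM}.

\begin{lemma}\label{lem:detect}
Let $(C_k,d)$, for $k\in\Z$, be complexes of abelian groups, with maps $F_k\colon C_k\to C_{k+1}$ and $H_k\colon C_k\to C_{k+2}$ such that
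\[
 dF_k+F_kd=0,\qquad dH_k+H_kd+F_{k+1}F_k=0.
\]
If each $F_{k+2}H_k+H_{k+1}F_k$ induces an isomorphism on homology, then $C_0\oplus C_1\oplus C_2$, with differential $d+F_0+F_1+H_0$, is acyclic.
\end{lemma}

Only finitely many values of $k$ are used in its proof.

\section{The Floer package of the elementary tangles}\label{sec:setup}

\subsection{Curved Floer complexes}
Let $\Sigma$ be a closed, connected, oriented surface of genus $g$, with a set $\pts$ of $2m\ge4$ basepoints. We use the same letter for a basepoint and its variable. An \emph{attaching set} $\betas$ consists of $N=g+m-1$ disjoint circles that cut $\Sigma$ into $m$ planar \emph{pieces}, each containing two basepoints. We call these pairs of basepoints the \emph{arcs} of $\betas$. Let $W_{\betas}$ be the sum of the products $pp'$ over the arcs, and let $a^{\betas}$ be the list of the sums $p+p'$. Then
\begin{equation}\label{eq:sigma}
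 W_{\betas}+\sigma_2(a^{\betas})=\sigma_2(\pts).
\end{equation}
For a domain $\phi$, write $\ind\phi$ for its Maslov index and $|\phi|=\sum_pn_p(\phi)$ for its total multiplicity at the basepoints.

An ordered family of attaching sets is \emph{admissible} if every nonzero periodic domain that avoids $\pts$ has multiplicities of both signs. For such a family we have modules $\CF(\betas,\betas')$ over $\Z[[\pts]]$ and operations $\mu_k$. These count holomorphic polygons of index $2-k$ in $\Sym^N(\Sigma)$, with weight $\prod p^{n_p(\phi)}$. The moduli spaces are oriented by the Lie group Pin structures on the tori, as in \cite{Sei,AM}. We write $\partial$ for the differential, and use the following standard facts.

\begin{enumerate}
\item[(F1)] The $A_\infty$-relations with two or more inputs hold. On $\CF(\alphas,\betas)$, the operator $\partial^2$ is the weighted count of index two disks on $\mathbb T_{\betas}$ through a generic point, minus the same count for $\mathbb T_{\alphas}$. This holds domain by domain, and the domain of such a disk is a single piece. See \cite{OS08,Zem17}, with orientations as in \cite{Sei,AM}.
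\item[(F2)] The two thin bigons between a circle and a small Hamiltonian translate of it have opposite signs. If $\betas'$ is a small translate of $\betas$, with top generator $\Theta\in\CF(\betas,\betas')$, then $\mu_2(\Theta,\cdot)$ is a quasi-isomorphism modulo the variables.
\item[(F3)] The sutured Floer complex and the minus version of the complex of a multi-pointed link are invariant, up to homotopy equivalence, under Heegaard moves \cite[Theorems~1.2 and~1.3]{AM}.
\end{enumerate}

The signs of the disks in (F1) matter for us, so we check them.

\begin{lemma}\label{lem:curv}
Every piece of every attaching set contributes to \textup{(F1)} with the same coefficient $\pm1$.
\end{lemma}

\begin{proof}
Suppose the piece is a disk. Then the holomorphic disks are Riemann maps times constants, and their count is a universal sign.

A general piece has a boundary circle that separates it from another piece, because $m\ge2$. Sliding this circle over the other boundary circles turns the piece into a disk, without changing the arcs. So it suffices to show that a handleslide preserves the weighted count.

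Let $\betas'$ be obtained from $\betas$ by a handleslide and small translations, so that $\CF(\betas,\betas')$ has $2^N$ generators. By (F2) and (F3), its homology modulo the variables has rank $2^N$. Thus $\partial$ vanishes modulo the variables. The quantity $\ind\phi-|\phi|$ vanishes on periodic domains, so it defines a grading, in which there is a unique top generator $\Theta$. An index one domain that leaves $\Theta$ and has $|\phi|\ge1$ would have to end at $\Theta$, which parity forbids. Hence $\partial\Theta=0$, and (F1) shows that the two counts agree.
\end{proof}

The common sign is a matter of convention, since twisting the operations by parity signs reverses it. We normalize it so that
\begin{equation}\label{eq:curv}
 \partial^2=W_{\betas}-W_{\alphas}\quad\text{on }\CF(\alphas,\betas).
\end{equation}

\subsection{The complex associated to a link}\label{ssec:link}
A pair $\alphas,\betas$ determines a pointed link $L$ in a $3$-manifold $Y$. Orient $L$ and name the basepoints $w_1,z_1,\dots,w_m,z_m$ in order, one component after another. Thus the arcs of $\alphas$ are $\{w_i,z_i\}$ and those of $\betas$ are $\{z_i,w_{i^+}\}$, where $i^+$ is the cyclic successor of $i$ on its component.

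The complex $\CFL(Y,L)$ is obtained from $\CF(\alphas,\betas)$ by setting all $z_i$ on the $j$-th component equal to one variable $V_j$. We write $U_j$ for the first $w_i$ on that component. The marked point lies on the arc $\{w_1,z_1\}$, so $U=w_1$ and $V=z_1$.

\begin{remark}
Theorems~\ref{thm:main} and~\ref{thm:kh} concern this usual multi-pointed model. Its independence of the number of basepoints is treated in \cite{OS08,Zem17} over $\F_2$, and in \cite[Section~7]{AE} over $\Z$ using coherent orientations. Our proofs need that independence only in $S^3$ with $V_j=0$, where we verify it in Lemma~\ref{lem:stab}.
\end{remark}

The following lemma describes $\C(Y,L)$ without reference to an orientation.

\begin{lemma}\label{lem:model}
There is a $\Z[[\pts]]$-linear chain map
\[
 \CF(\alphas,\betas)\otimes K[a^{\alphas},a^{\betas}]^{\vee}\longrightarrow\C(Y,L)
\]
that is a homotopy equivalence over $\Z[[U,V]]$.
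\end{lemma}

\begin{proof}
The source has potential zero by \eqref{eq:sigma}, \eqref{eq:curv}, and Lemma~\ref{lem:sym}. By the same lemma we may order the lists as $a_i=w_i+z_i$ and $b_i=z_i+w_{i^+}$. Then
\[
 y_i=z_{i+1}-z_i+w_{i+1}-w_{i^+}.
\]
If $i$ is not the last index of a component, this is $z_{i+1}-z_i$. If $i$ is the last index of the $j$-th component, it is $U_{j+1}+V_{j+1}-U_j-V_j$ modulo the forms of the first kind. The $y_i$, the $w_i$, and $z_1$ form a basis of the linear forms, so Lemma~\ref{lem:exclude} applies.
\end{proof}

\subsection{The objects associated to the three tangles}\label{ssec:objects}
We allow several crossings at once. A \emph{skein diagram} with $n$ crossings consists of $\Sigma$, $\pts$, an attaching set $\alphas$, and the following curves.

First, there is a set $\gammas$ of $N-n$ disjoint circles with planar complementary regions. Of these regions, $n$ contain four basepoints and the others contain two. We call the former \emph{crossings}.

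Second, cap off a crossing $c$ to a sphere. In it there are three circles $\beta_{c,k}$, for $k\in\Z/3$, placed like the three coordinate great circles. The basepoints lie in four octants, no two of which share a side, and all the caps lie in one of these four. The other four octants are the \emph{empty triangles}. The three circles split the basepoints into pairs in the three possible ways, and they encode the three elementary tangles. We order them cyclically so that the empty triangles are counted by $\mu_2$ for $(\beta_{c,0},\beta_{c,1},\beta_{c,2})$. This is the configuration of \cite[Section~4.2]{VW}.

For $u$ in a large finite box in $\Z^n$, let $\betas_u$ be a small Hamiltonian translate of $\gammas\cup\{\beta_{c,u_c}\}_c$. We require any two translates of a circle to meet in two points. For $\beta_{c,k}$, we put these points along a side of one fixed empty triangle. Let $L_u$ be the link determined by $\alphas$ and $\betas_u$.

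Let $\nu$ be a small neighborhood of these curves and the empty triangles. It is a disjoint union of annuli and four-holed spheres, and each component of $\Sigma\setminus\nu$ contains a basepoint. So a domain for the $\betas_u$ that avoids $\pts$ is supported in $\nu$. Any two empty triangles at a crossing occupy opposite quadrants at a vertex, so a periodic domain of this kind is a sum of thin domains between translates. These have signed area zero. The family $\{\betas_u\}$ is therefore admissible, and after the usual winding of $\alphas$ so is the whole diagram.

Introduce one new variable $s_c$ for each crossing, and put $R=\Z[[\pts,s_1,\dots,s_n]]$. Fix a crossing $c$, call its basepoints $p_1,\dots,p_4$, and write $s=s_c$. If $\beta_{c,k}$ pairs $p_1$ with $p_i$ and $p_j$ with $p_l$, define
\begin{equation}\label{eq:K}
 K_{c,k}=K(p_1+p_i-s;\ p_j+p_l-s).
\end{equation}
Its potential is $(p_1+p_i)(p_j+p_l)-s\bar s$, where $\bar s=p_1+p_2+p_3+p_4-s$. Let $\mathbf s$ be the list obtained from $a^{\betas_u}$ by replacing the two entries at each crossing $c$ by $s_c,\bar s_c$. It does not depend on $u$. Define
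\[
 \A=\bigl(\alphas,\ K[a^{\alphas},\mathbf s]\bigr),\qquad
 \B_u=\Bigl(\betas_u,\ \bigotimes_cK_{c,u_c}\Bigr).
\]
For each of these pairs $(\betas,K)$, equation \eqref{eq:sigma} shows that $W_{\betas}$ plus the potential of $K$ equals $\sigma_2(\pts)-\sigma_2(\mathbf s)$. Hence
\[
 \Hom\bigl((\betas,K),(\betas',K')\bigr)=\CF(\betas,\betas')\otimes\Hom(K,K')
\]
is a complex over $R$, whose differential we denote by $d$. For $k\ge2$, we extend $\mu_k$ by composing matrices. The Leibniz rule for matrices and (F1) show that we obtain a directed $A_\infty$-category, without curvature. For its operations we use the signs of \cite{Sei}. Put $\C_u=\Hom(\A,\B_u)$.

\begin{lemma}\label{lem:Cu}
There is an $R$-linear chain map $\C_u\to\C(Y,L_u)$ that is a homotopy equivalence over $\Z[[U,V]]$. On the target, $s_c$ acts as the sum over an arc of $\betas_u$ at $c$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:exclude} to the factors \eqref{eq:K}. This sets $s_c=p_j+p_l$ and turns $\mathbf s$ into a reordering of $a^{\betas_u}$. Now apply Lemma~\ref{lem:model}.
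\end{proof}

\subsection{Proof of the main theorem}\label{ssec:mainproof}
Give $\Z^n$ the product order, and let $e_c$ be the standard basis vectors. We prove the following proposition in Section~\ref{sec:poly}.

\begin{proposition}\label{prop:key}
After shifts of parity, $\bigoplus_{u\in\{0,1,2\}^n}\C_u$ has an $R$-linear differential with these properties.
\begin{enumerate}
\item Its component $\C_u\to\C_v$ vanishes unless $u\le v$, and is the given differential when $u=v$.
\item Each subquotient $\C_u\oplus\C_{u+e_c}\oplus\C_{u+2e_c}$ is contractible over $R$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Place four basepoints where the links meet the boundary of the ball. Outside the ball, place any even number of further basepoints on each strand, and a positive even number on each closed component. Label the arcs between basepoints alternately $\alpha$ and $\beta$, so that the two arcs in the ball are $\beta$-arcs. We arrange for the marked point to lie on an $\alpha$-arc.

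Remove the ball and a neighborhood of the link from $Y$, and put a meridional suture at each basepoint. The four-holed sphere on the ball is then a component of $R_+$. A Heegaard diagram for this sutured manifold gives $\Sigma$, $\alphas$, and $\gammas$. The three tangles are recovered by attaching a $2$-handle along one of three circles in the four-holed sphere. Moving the caps changes these circles only by slides over $\gammas$, so we obtain a skein diagram with one crossing.

By Proposition~\ref{prop:key}, $\C_0\oplus\C_1\oplus\C_2$ is contractible. Thus $\C_0\to\C_1\to\C_2$ extends to a distinguished triangle in the homotopy category. Its rotations, together with Lemma~\ref{lem:Cu}, give the theorem.
\end{proof}

\section{The skein relation via holomorphic polygon counts}\label{sec:poly}

Unless stated otherwise, the indices in this section lie in $\{0,1,2\}^n$. The arguments apply equally to any translate of this box.

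\subsection{Gradings and polygon counts}
A generator of $\CF(\betas_u,\betas_v)$ chooses one of two intersection points on each circle of $\betas_u$. For two translates of the same circle, there is an \emph{upper} point, which is the source of the thin bigons, and a \emph{lower} point. Define the \emph{degree} of a generator to be minus the number of its lower points. Give all variables degree $-1$ and constant matrices degree $0$. Then $\Hom(\B_u,\B_v)$ lies in degrees at most $0$.

\begin{lemma}\label{lem:degree}
For $u_0<\dots<u_k$, the operation $\mu_k$ on $\B_{u_0},\dots,\B_{u_k}$ has degree $k-2$.
\end{lemma}

\begin{proof}
We first show that $\ind\phi-|\phi|$ depends only on the corners of $\phi$. Each $\beta_{c,j}$ bounds a disk that is a piece of any attaching set containing it. Subtracting such disks and thin domains from a periodic domain, we can move its boundary onto $\betas_{u_0}$. It is then a sum of pieces. Adding a piece raises both $\ind\phi$ and $|\phi|$ by $2$, and adding a thin periodic domain changes neither.

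Corners of degree $0$ can be connected by splicing three kinds of domains: empty triangles, small triangles involving translates, and bigons between $\beta_{c,j}$ and $\beta_{c,j'}$ that contain one basepoint and no caps. Each has $\ind\phi=|\phi|$. A thin bigon has $\ind\phi-|\phi|=1$ and lowers the degree by one. So, in general, $\ind\phi-|\phi|$ is the total degree of the inputs minus the degree of the output. The lemma follows, since $\mu_k$ counts index $2-k$ and the factorizations have linear entries.
\end{proof}

\begin{lemma}\label{lem:count}
Set all variables to zero.
\begin{enumerate}
\item The differential of $\CF(\betas_u,\betas_v)$ vanishes.
\item Suppose $u<v<w$, and no coordinate changes in both steps. The product of two generators of degree $0$ is, up to sign, the generator of degree $0$ that uses the corresponding points at the crossings where a change occurs.
\item Consider $\betas_u,\betas_{u+e_c},\betas_{u+2e_c},\betas_{u+3e_c}$. Of the eight triples of degree $0$ generators between consecutive sets, exactly one has nonzero $\mu_3$. Its value is $\pm\Theta$.
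\end{enumerate}
\end{lemma}

\begin{proof}
All domains lie in $\nu$. For a product complex structure, a polygon is a tuple of polygons in the components of $\nu$ with a common conformal structure. In (1), the only rigid bigons are the thin ones, which cancel by (F2). In (2), each component of $\nu$ contributes exactly one small triangle.

For (3), the count in the component at $c$ is made in \cite[Section~4.2]{VW}. There is just one rigid quadrilateral. It is the chosen empty triangle, with a fourth corner at the upper intersection point of the two translates along its side.

In every other component, the four curves are translates of one circle. Upper inputs admit no domain of index less than $0$, and index $0$ forces an upper output. Polygons of index $0$ in a surface are regular for each conformal structure. These quadrilaterals therefore cover the interval of conformal structures. The covering has one sheet, since at an end of the interval there is a unique pair of small triangles. So the fiber product is a single regular point.
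\end{proof}

\subsection{The skein morphisms}
Let $I$ be the $2\times2$ identity matrix, and put $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Then $I$ is even and $J$ is odd.

\begin{lemma}\label{lem:cycles}
For $u<v$, the cycles of degree $0$ in $\Hom(\B_u,\B_v)$ form an infinite cyclic group. If $v=u+e_c$, a generator is
\begin{equation}\label{eq:g}
 g=\eta\otimes J\pm\eta'\otimes I.
\end{equation}
Here $\eta,\eta'$ are the two generators of degree $0$, and the matrices act on the factor at $c$, with the identity on the other factors.
\end{lemma}

\begin{proof}
Let $T$ be the $R$-span of the degree $0$ generators of $\CF(\betas_u,\betas_v)$. It has rank $2^r$, where $r$ is the number of crossings with $u_c\ne v_c$. By Lemmas~\ref{lem:degree} and~\ref{lem:count}(1), $\partial$ preserves $T$ and has linear entries on it.

At a crossing with $u_c\ne v_c$, renumber $p_2,p_3,p_4$ so that the two pairings are $12|34$ and $14|23$. Put $x_c=p_4-p_2$ and $y_c=p_1-p_3$. Then
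\[
 x_cy_c=(p_1p_4+p_2p_3)-(p_1p_2+p_3p_4).
\]
So $\partial^2=\sum x_cy_c$ on $T$, and Lemma~\ref{lem:rigid} identifies $T$ with $K(x;y)$ up to parity.

The subcomplex spanned by the elements of degree $0$ is now a tensor product over the crossings. Its factors have linear entries in disjoint sets of variables. A constant element is a cycle exactly when the coefficient of every variable in $d$ kills it. So the group of such cycles is the tensor product of the corresponding groups for the factors.

If $u_c=v_c$, the factor is $\End(K_{c,u_c})$. The two entries in \eqref{eq:K} are independent, so a constant cycle supercommutes with both off-diagonal matrix units. It is a multiple of $I$.

If $u_c\ne v_c$, drop the subscript $c$. The factor is $K(x;y)\otimes\Hom(K,K')$, where $K$ and $K'$ have differentials
\[
 D=\begin{pmatrix}0&p_3+p_4-s\\p_1+p_2-s&0\end{pmatrix},\qquad
 D'=\begin{pmatrix}0&p_2+p_3-s\\p_1+p_4-s&0\end{pmatrix}.
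\]
Name the basis of $K(x;y)$ so that $\partial\eta=x\eta'$ and $\partial\eta'=y\eta$. The coefficient of $s$ shows that the matrices in a constant cycle supercommute with $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. So they lie in the span of $I$ and $J$. We compute
\[
 dI=D'-D=xJ,\qquad dJ=D'J+JD=-yI.
\]
Put $\varepsilon=(-1)^{|\eta|}$ and $g=\eta\otimes J+\varepsilon\,\eta'\otimes I$. It follows that
\begin{equation}\label{eq:bdry}
 d(\eta\otimes I)=\varepsilon xg,\qquad d(\eta'\otimes J)=yg,\qquad dg=0,
\end{equation}
while $d(\eta\otimes J)\ne0$. Since $x$ and $y$ are independent, the constant cycles are exactly the multiples of $g$. When $r=1$, the basis $\eta,\eta'$ consists of the two intersection points up to sign, because it is homogeneous for parity.
\end{proof}

Choose a generator $g_{uv}$ for each $u<v$. It is homogeneous for parity.

\begin{lemma}\label{lem:products}
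Let $u<v<w$.
\begin{enumerate}
\item If no coordinate changes in both steps, then $\mu_2(g_{vw},g_{uv})=\pm g_{uw}$.
\item If $v=u+e_c$ and $w=u+2e_c$, then $\mu_2(g_{vw},g_{uv})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the product is a cycle of degree $0$, so it equals $\lambda g_{uw}$ for some $\lambda\in\Z$. It can be computed modulo the variables. In (1), Lemma~\ref{lem:count}(2) and the description of the generators as tensor products show that its nonzero coefficients are $\pm1$. Thus $\lambda=\pm1$.

In (2), let the pairings at $c$ for $u,v,w$ be $12|34$, $14|23$, and $13|24$. By \eqref{eq:bdry}, $(p_1-p_3)g_{uv}$ is the boundary of an element $\xi$ of degree $0$. Hence
\[
 \lambda(p_1-p_3)\,g_{uw}=\pm d\,\mu_2(g_{vw},\xi).
\]
The element $\mu_2(g_{vw},\xi)$ has degree $0$. So the coefficients on the right are combinations of the variables at other crossings and of the forms
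\[
 p_1-p_4,\quad p_2-p_3,\quad p_1+p_2-s,\quad p_3+p_4-s,\quad p_1+p_3-s,\quad p_2+p_4-s.
\]
All of these vanish when $p_1=p_4=s=1$ and the other variables are $0$. At that point $p_1-p_3=1$, so $\lambda=0$.
\end{proof}

\subsection{Proof of the key proposition}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Consider the generators $g_{u,u+e_c}$ on the edges of the cubical complex $[0,2]^n$. By Lemma~\ref{lem:products}(1), their parities form a cocycle. So we may shift the parities of the $\B_u$ to make all of them odd.

The two products around a square agree up to sign. Assign $+1$ to the square if they are opposite and $-1$ if they are equal. The six products along monotone paths across a $3$-cube are nonzero, by Lemma~\ref{lem:products}(1). They are associative, since $\mu_3$ has positive degree. Comparing them in cyclic order shows that the product of the signs of the six faces is $1$. The signs thus form a cocycle, and so a coboundary. We may therefore change the signs of the edge generators so that every square anticommutes. Let $f$ be the sum of the resulting edge generators.

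We have $\mu_1(f)=0$. We have $\mu_2(f,f)=0$ by the choice of signs and Lemma~\ref{lem:products}(2). For $k\ge3$, the element $\mu_k(f,\dots,f)$ has positive degree, and so it vanishes. Consequently
\[
 \xi\longmapsto\sum_{k\ge1}\mu_k(f,\dots,f,\xi)
\]
is a differential on $\bigoplus\C_u$. It satisfies (1).

To prove (2), we may set all variables to zero, by Lemma~\ref{lem:nak}. Extend the given line to the objects $\B_{u+ke_c}$. Choose parities and generators so that consecutive objects are joined by odd cycles $f_k$ of the form \eqref{eq:g}. Define
\[
 F_k=\mu_2(f_k,\cdot),\qquad H_k=\mu_3(f_{k+1},f_k,\cdot).
\]
Since $\mu_2(f_{k+1},f_k)=0$, the $A_\infty$-relations give the two identities in Lemma~\ref{lem:detect}. They also show that $F_{k+2}H_k+H_{k+1}F_k$ agrees on homology, up to signs, with
\[
 \mu_2\bigl(\mu_3(f_{k+2},f_{k+1},f_k),\,\cdot\,\bigr).
\]
By \eqref{eq:g} and Lemma~\ref{lem:count}(3), the inner term is $\pm\Theta\otimes J^i$ for some $i$. The matrix $J$ is invertible, and the differentials of the factorizations are now zero. So this map is a quasi-isomorphism by (F2), and Lemma~\ref{lem:detect} applies.
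\end{proof}

\subsection{The sutured triangle}

\begin{proof}[Proof of Theorem~\ref{thm:sutured}]
Choose a sutured Heegaard diagram $(\Sigma,\alphas,\gammas)$ for the part of $M_k$ outside the ball. The four-holed sphere on the ball lies in $R_+$, and we may isotope it into $\Sigma\setminus\gammas$. Placing the three circles in it gives diagrams $(\Sigma,\alphas,\betas_k)$ for the $M_k$. We take translates and achieve admissibility as before.

By the hypothesis on the sutures, each component of $\Sigma\setminus\nu$ meets $\partial\Sigma$. So all polygons for the $\betas_k$ lie in $\nu$. The surface $\nu$ with its curves also occurs in a skein diagram of genus zero with one crossing. The polygons and their orientations depend only on $\nu$. Hence the operations among the $\betas_k$ agree with those of that skein diagram, taken modulo its variables.

Identify $\Z\epsilon_0\oplus\Z\epsilon_1$ with $\Z[J]=\Z\oplus\Z J$, where $J^2=-1$. We obtain cycles $f_k$ of the form \eqref{eq:g} with $\mu_2(f_{k+1},f_k)=0$ and $\mu_3(f_{k+2},f_{k+1},f_k)=\pm\Theta\otimes J^i$. The last paragraph of the preceding proof now gives an acyclic complex
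\[
 E=\bigoplus_{k=0}^2\CF(\alphas,\betas_k)\otimes\Z[J],
\]
where $\CF$ is the sutured complex. The matrices in the differential $d$ act by left multiplication. So right multiplication by $J$, with the appropriate parity sign, is an odd automorphism $\rho$ of $E$ that preserves the three summands.

The even part of $E$, with differential $\rho d$, is then acyclic. It has a three-step filtration. The $k$-th quotient has homology
\[
 \bigl(\SFH(M_k;\Z)\otimes\Z[J]\bigr)^{\mathrm{even}}\cong\SFH(M_k;\Z),
\]
which gives the exact triangle.
\end{proof}

Modulo $2$, the maps $\SFH(M_0)\to\SFH(M_1)\to\SFH(M_2)$ count triangles with a corner at $\eta+\eta'$, as in \cite{VW}.

\section{Comparison with Khovanov homology}\label{sec:kh}

\subsection{The cube of resolutions}
Let $D\subset S^2$ be as in Theorem~\ref{thm:kh}, with $n$ crossings. Take $\Sigma=S^2$, and put a basepoint near each end of each of the $2n$ edges. Let $\alphas$ encircle the pairs of basepoints on all edges but one. Let $\gammas$ encircle the quadruples of basepoints at all crossings but one. This gives a skein diagram, which we label so that $L_{(2,\dots,2)}=L$. The links $L_u$ with $u\in\{0,1\}^n$ are the complete resolutions of $D$.

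On the sphere, each circle of an attaching set bounds a union of its pieces. So any corners are joined by a domain, and every periodic domain is a sum of pieces. Hence $\ind\phi-|\phi|$ depends only on the corners, even for polygons involving $\alphas$. It is additive under splicing, so it extends the degree of Lemma~\ref{lem:degree} to all the $\C_u$. The differential of Proposition~\ref{prop:key} has degree $-1$. In particular all sums are finite, and from now on we use polynomial rings.

Let $Q_j=\{0,1\}^j\times\{2\}^{n-j}$. The subquotient indexed by $Q_j\cup Q_{j-1}$ is filtered by the lines in the $j$-th direction, so it is contractible. It follows that the complexes indexed by $Q_j$ and $Q_{j-1}$ are homotopy equivalent. With Lemma~\ref{lem:Cu}, we obtain
\begin{equation}\label{eq:cube}
 \C(S^3,L)\simeq\bigoplus_{u\in\{0,1\}^n}\C_u,
\end{equation}
where the right side has the differential of Proposition~\ref{prop:key}.

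\subsection{The vertices}
We first record the stabilization result that we need; compare \cite{MOS}.

\begin{lemma}\label{lem:stab}
For a link in $S^3$ with $\ell$ components, the homotopy type of $\CFL/(V_1,\dots,V_\ell)$ over $\Z[U_1,\dots,U_\ell]$ does not depend on the number of basepoints.
\end{lemma}

\begin{proof}
By (F3), it suffices to consider one model stabilization. Replace a basepoint $z$ by three points $z,w',z'$ in a small disk. Add an $\alpha$-circle and a $\beta$-circle, one around $z,w'$ and the other around $w',z'$, meeting in two points.

Consider a positive domain that avoids $z$ and $z'$. Let $i$ be its multiplicity at $w'$, and let $j$ be its multiplicity just outside the two circles. The corner conditions give $i+j=0$ if the domain begins and ends at the same new point. Otherwise they give $i+j=1$, and the domain goes between the new points in a fixed direction. If $i=1$ and the domain supports a rigid curve, then it is the bigon containing $w'$.

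So if $C$ is the old complex, the new one is the cone of a map $\pm w'+\xi\colon C[w']\to C[w']$, with $\xi$ independent of $w'$. This map is split injective over the old variables, and its cokernel is $C$.
\end{proof}

\begin{lemma}\label{lem:unlink}
Suppose $L_u$ is an unlink with $\ell$ components. Then $H_u=H_*(\C_u)$ is isomorphic to $R/I_u$, and is generated by a homogeneous element. The ideal $I_u$ equates all the $s_c$ and all sums $p+p'$ over arcs of $\alphas$ and $\betas_u$, and also equates all the products $pp'$ over these arcs. Writing $h$ and $t$ for the common sum and product, we have $H_u\cong A^{\otimes\ell}$, with the tensor product taken over $\Z[h,t]$.
\end{lemma}

\begin{proof}
Orient $L_u$ and let $C=\CFL(S^3,L_u)$. We need two families of homotopies. As in \cite{Zem17}, differentiating \eqref{eq:curv} with respect to $z_i$ shows that $w_i$ is homotopic to $w_{i^+}$. Next, let $q$ be a point off the curves, and count the curves in $\partial$ with the extra factor $n_q(\phi)$. By (F1), this is a homotopy between the products $pp'$ of the $\alphas$-piece and the $\betas_u$-piece that contain $q$. Since $\Sigma$ is connected, the elements $T_j=U_jV_j$ are all homotopic. These last homotopies preserve the Alexander multigrading.

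With two basepoints per component, the unlink has a diagram in which $\alphas$ is a translate of $\betas$. By Lemma~\ref{lem:stab} and (F2), the homology of $C/(U_j,V_j)_j$ is therefore free of rank $2^{\ell-1}$, in a single Alexander multigrading. The degree on $C$ is bounded above. So homological perturbation gives a homotopy equivalent complex over $\Z[U_j,V_j]_j$ that is free on this homology. Its differential preserves the Alexander multigrading, so the entries are polynomials in the $T_j$ without constant term. Thus
\[
 C\simeq C_0\otimes_{\Z[T_1,\dots,T_\ell]}\Z[U_1,V_1,\dots,U_\ell,V_\ell],
\]
where the $T_j$ are homotopic on $C_0$, and $C_0/(T_1,\dots,T_\ell)=\Z^{2^{\ell-1}}$ has zero differential.

On $C_0/(T_1)$, each of $T_2,\dots,T_\ell$ is null-homotopic. Taking their cones in turn gives
\[
 H_*\bigl(C_0/(T_1)\bigr)^{\oplus2^{\ell-1}}\cong\Z^{2^{\ell-1}}.
\]
Hence $H_*(C_0/(T_1))\cong\Z$. A second application of homological perturbation gives $H_*(C_0)\cong\Z[T_1]$. By flat base change,
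\[
 H_*(C)\cong\Z[U_1,V_1,\dots,U_\ell,V_\ell]/(U_jV_j-U_1V_1)_j.
\]
This module is free over the polynomial ring on the sums $U_j+V_j$. So the differences of these sums form a regular sequence on both $C$ and $H_*(C)$, and dividing by them commutes with taking homology. The result follows from Lemma~\ref{lem:Cu}.
\end{proof}

\subsection{The edges}
Color the regions of $D$ like a checkerboard, and orient each edge as the boundary of a black region. We choose the coloring so that this agrees with the orientation of $L$ on the marked edge.

Every circle $Z$ of a complete resolution is coherently oriented. In $H_u$, the initial basepoints of all edges of $Z$ therefore act by the same element $X_Z$, and the terminal ones act by $h-X_Z$. This identifies $H_u$ with the usual module at the vertex $u$ of the Khovanov cube, compatibly with the action of $U$ and $V$.

\begin{lemma}\label{lem:edges}
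For $u$ and $v=u+e_c$ in $\{0,1\}^n$, the induced map $H_u\to H_v$ is, up to sign, the merge or split map of \eqref{eq:frob}.
\end{lemma}

\begin{proof}
Let $w=u+2e_c$. Proposition~\ref{prop:key} gives an exact triangle of homogeneous $R$-linear maps
\[
 H_u\to H_v\to H_w\to H_u.
\]
The link $L_w$ has a diagram with one crossing, so it is an unlink. Its number of components is the smaller of those of $L_u$ and $L_v$. By Lemma~\ref{lem:unlink}, all three modules are free over $\Z[h,t]$.

For a merge, the ranks are $2r,r,r$ for some $r$. Exactness forces $H_v\to H_w$ to have rank zero, and hence to vanish. So $H_u\to H_v$ is onto. Being homogeneous, it sends $1$ to $\pm1$, and linearity shows that it is the merge map up to sign.

For a split into circles $Z$ and $Z'$, the ranks are $r,2r,r$. Now $H_w\to H_u$ vanishes, and we have a short exact sequence
\[
 0\to R/I_u\to R/I_v\to R/I_w\to0.
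\]
The surjection sends $1$ to $\pm1$, so its kernel is the image of $I_w$. One strand of the crossing joins two initial basepoints, and the other joins two terminal ones. The two initial basepoints lie on $Z$ and $Z'$. The image of $I_w$ is therefore generated by $X_Z+X_{Z'}-h$; the other relations of $I_w$ follow from this one and $I_v$. The image of $1\in R/I_u$ is a homogeneous generator of this ideal, so it is $\pm(X_Z+X_{Z'}-h)$. By linearity, the map is $\pm\Delta$.
\end{proof}

\subsection{Proofs of the remaining results}

\begin{proof}[Proof of Theorem~\ref{thm:kh}]
Both $\C_u$ and $H_u$ are free over $A=\Z[U,V]$, which has finite global dimension. So they are homotopy equivalent over $A$. Applying homological perturbation to \eqref{eq:cube}, we obtain a differential $d_1+d_2+\dotsb$ on $\bigoplus_uH_u$, where $d_k$ raises $|u|=\sum u_c$ by $k$.

By Lemma~\ref{lem:edges}, $d_1$ consists of the Khovanov edge maps with some signs. The Khovanov composite around any square is nonzero over $\Z$, and $d_1^2=0$. So the signs make every square anticommute. Any two such choices of signs give isomorphic complexes, and hence $d_1$ is a Khovanov differential.

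Each $H_u$ is cyclic, so it lies in a single parity. The edge maps are odd and nonzero, so this parity is $|u|$ plus a constant. Therefore $d_k=0$ for even $k$.

Let $i$ and $q$ be the homological and quantum gradings. The variables and the edge maps lower both our degree and $q/2-i$ by one. These two gradings thus agree up to an overall shift. Since $d_k$ has degree $-1$, it raises $q$ by $2k-2$.

The rule that labels the resolutions $0$ and $1$ is the same at every crossing of every diagram. So $d_1$ is either always the differential of $\CKh(D)$ or always that of $\CKh(\overline D)$. The trefoil decides which, and we may work modulo $2$. The Khovanov complex of the right-handed trefoil reduces to generators $x_0,x_2,x_3$, indexed by homological grading, with $d_1x_2=(U-V)x_3$. The only possible higher differential sends $x_0$ to a linear form times $x_3$. So $x_3$ is a nonzero torsion class in the total homology. The full knot Floer complex of the right-handed trefoil has $\partial b=Ua+Vc$, and its homology is torsion-free. Hence the mirror occurs.
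\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ss}]
Theorem~\ref{thm:kh} is a homotopy equivalence over $\Z[U,V]$, so we may tensor it with any module. The homological grading filters the right side, with finitely many steps. For a knot, set $V=0$ or $U=V=0$, and extend coefficients. Lemma~\ref{lem:stab} identifies the limits of the two spectral sequences with $\mathrm{HFK}^-$ and $\HFKh$.

For a link, let $C=\C(S^3,L)\otimes_{\Z[U,V]}\F$, where $U$ and $V$ act by zero. The spectral sequence gives
\[
 \dim H_*(C)\le\dim\Kht(\overline L;\F)=\dim\Kht(L;\F).
\]
In $C$ we have $V_j=-U_j$. So setting $U_2,\dots,U_\ell$ to zero gives a complex whose homology is $\HFLh(L;\F)$, by Lemma~\ref{lem:stab}. Each of these $\ell-1$ steps is a mapping cone, and at most doubles the dimension of the homology.
\end{proof}

\begin{thebibliography}{Won17}

\bibitem[AM]{AM} M.~Abouzaid and C.~Manolescu, \emph{Canonical orientations in Heegaard Floer theory}, arXiv:2510.20062.

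\bibitem[AE]{AE} A.~Alishahi and E.~Eftekhary, \emph{A refinement of sutured Floer homology}, J. Symplectic Geom. \textbf{13} (2015), 609--743.

\bibitem[BL]{BL} J.~A. Baldwin and A.~S. Levine, \emph{A combinatorial spanning tree model for knot Floer homology}, Adv. Math. \textbf{231} (2012), 1886--1939.

\bibitem[BLS]{BLS} J.~A. Baldwin, A.~S. Levine, and S.~Sarkar, \emph{Khovanov homology and knot Floer homology for pointed links}, J. Knot Theory Ramifications \textbf{26} (2017), 1740004.

\bibitem[Dow]{Dow} N.~Dowlin, \emph{A spectral sequence from Khovanov homology to knot Floer homology}, J. Amer. Math. Soc. \textbf{37} (2024), 951--1010.

\bibitem[Eft]{Eft} E.~Eftekhary, \emph{Skein exact triangles in knot Floer homology}, arXiv:2509.08317.

\bibitem[Juh]{Juh} A.~Juh\'asz, \emph{Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol. \textbf{6} (2006), 1429--1457.

\bibitem[Kho]{Kho06} M.~Khovanov, \emph{Link homology and Frobenius extensions}, Fund. Math. \textbf{190} (2006), 179--190.

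\bibitem[KR]{KR} M.~Khovanov and L.~Rozansky, \emph{Matrix factorizations and link homology}, Fund. Math. \textbf{199} (2008), 1--91.

\bibitem[KM]{KM} P.~B. Kronheimer and T.~S. Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{113} (2011), 97--208.

\bibitem[Man]{Man07} C.~Manolescu, \emph{An unoriented skein exact triangle for knot Floer homology}, Math. Res. Lett. \textbf{14} (2007), 839--852.

\bibitem[MOS]{MOS} C.~Manolescu, P.~Ozsv\'ath, and S.~Sarkar, \emph{A combinatorial description of knot Floer homology}, Ann. of Math. (2) \textbf{169} (2009), 633--660.

\bibitem[Nah1]{Nah1} G.~Nahm, \emph{An unoriented skein exact triangle in unoriented link Floer homology}, arXiv:2501.01047.

\bibitem[Nah2]{Nah2} G.~Nahm, \emph{Spectral sequences in unoriented link Floer homology}, arXiv:2505.01914.

\bibitem[OS04]{OS04} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. \textbf{186} (2004), 58--116.

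\bibitem[OS05]{OS05} P.~Ozsv\'ath and Z.~Szab\'o, \emph{On the Heegaard Floer homology of branched double-covers}, Adv. Math. \textbf{194} (2005), 1--33.

\bibitem[OS08]{OS08} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks, link invariants and the multi-variable Alexander polynomial}, Algebr. Geom. Topol. \textbf{8} (2008), 615--692.

\bibitem[PW]{PW} I.~Petkova and C.-M.~M. Wong, \emph{Skein relations for tangle Floer homology}, arXiv:1611.04065.

\bibitem[Ras03]{Ras03} J.~Rasmussen, \emph{Floer homology and knot complements}, Ph.D. thesis, Harvard University, 2003.

\bibitem[Ras05]{Ras05} J.~Rasmussen, \emph{Knot polynomials and knot homologies}, Geometry and topology of manifolds, Fields Inst. Commun., vol.~47, Amer. Math. Soc., 2005, 261--280.

\bibitem[Sei]{Sei} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, Z\"urich, 2008.

\bibitem[VW]{VW} D.~S. Vela-Vick and C.-M.~M. Wong, \emph{An unoriented skein relation via bordered--sutured Floer homology}, arXiv:1811.00134.

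\bibitem[Won]{Won17} C.-M.~M. Wong, \emph{Grid diagrams and Manolescu's unoriented skein exact triangle for knot Floer homology}, Algebr. Geom. Topol. \textbf{17} (2017), 1283--1321.

\bibitem[Zem]{Zem17} I.~Zemke, \emph{Quasistabilization and basepoint moving maps in link Floer homology}, Algebr. Geom. Topol. \textbf{17} (2017), 3461--3518.

\bibitem[Zib]{Zib20} C.~Zibrowius, \emph{Peculiar modules for 4-ended tangles}, J. Topol. \textbf{13} (2020), 77--158.

\end{thebibliography}

\end{document}
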